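\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\R}{{\bf R}}
\newcommand{\sph}[1]{{\bf S}^{#1}}
\newcommand{\bd}{\partial}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\LL}{\mathcal L}

\title[Optimal estimates for the whole Robin spectrum]{Optimal estimates for the whole Robin spectrum on surfaces of non-negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega$ be a compact surface with Gauss curvature at least $K\geq0$, whose boundary has geodesic curvature at least $H\geq0$, where $(K,H)\neq(0,0)$. Let $D$ be the disc on which these curvatures equal $K$ and $H$. We prove that $\lambda_k(\Omega,\sigma)\geq\lambda_k(D,\sigma)$ for every index $k$ and every Robin parameter $\sigma\in[0,\infty]$, Neumann and Dirichlet conditions included. When $0<\sigma<\infty$, equality for a single $k$ forces $\Omega$ to be isometric to $D$. The case $k=1$ is a theorem of Savo, and under his hypotheses the extension to all $k$ is false in dimension at least three.

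The estimate follows from a boundary version of Caffarelli's contraction theorem: there is a $1$-Lipschitz map of $D$ onto $\Omega$ which preserves the normalized area and the boundary. The same method compares convex domains of the sphere with the hemisphere in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Definition and some known facts}
In this paper $\Omega$ is a compact, connected Riemannian manifold of dimension $n\geq2$ with non-empty smooth boundary. We write $\Delta$ for its non-negative Laplacian and $N$ for the inner unit normal. For $\sigma\in[0,\infty]$, let $\lambda_1(\Omega,\sigma)\leq\lambda_2(\Omega,\sigma)\leq\dots$ be the eigenvalues of
\[
\Delta u=\lambda u\ \text{ on }\Omega,\qquad \frac{\bd u}{\bd N}=\sigma u\ \text{ on }\bd\Omega .
\]
The values $\sigma=0$ and $\sigma=\infty$ stand for the Neumann and Dirichlet problems. The eigenvalues are the min-max values of
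\[
\mathcal R_\Omega(u)=\frac{\int_\Omega|\nabla u|^2+\sigma\int_{\bd\Omega}u^2}{\int_\Omega u^2};
\]
for $\sigma=\infty$ the boundary term is dropped and $u$ vanishes on $\bd\Omega$.

\subsection{Some known eigenvalue estimates}
Following Savo \cite{S}, we say that $\Omega$ has \emph{curvature data} $(K,H)$ if its Ricci curvature is at least $(n-1)K$ and the mean curvature of $\bd\Omega$ is at least $H$. The mean curvature is normalized to be $1$ on the boundary of the Euclidean unit ball. Suppose that the space form $M_K$ contains a ball $D=D(K,H)$ whose boundary has mean curvature $H$. Then, by \cite[Theorem 4]{S},
\begin{equation}\label{savo}
\lambda_1(\Omega,\sigma)\geq\lambda_1(D,\sigma)\qquad(\sigma>0).
\end{equation}
The Dirichlet case goes back to Kasue \cite{K2}. In a space form, \eqref{savo} also holds for every domain contained in $D$: see Giorgi and Smits \cite{GS} for $\R^n$, and \cite[Theorem 5]{S} in general.

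These results depend on the positivity of the first eigenfunction, and they say nothing sharp about the rest of the spectrum. Beyond $k=1$, the classical comparison is the Lichnerowicz-type bound for the first positive Neumann eigenvalue when $K>0$ and the boundary is convex \cite{E}. Under a volume constraint there are sharp lower bounds for $\lambda_2$ (see \cite{L,CWZ}), sharp upper bounds for $\lambda_3$ on surfaces \cite{WW}, and bounds for all $k$ on unions of rectangles \cite{FK}.

\subsection{Higher eigenvalues and contractions}
A way to compare entire spectra was found by E.~Milman \cite{M}. He observed that a measure preserving $1$-Lipschitz map compares all eigenvalues at once. He applied this to Caffarelli's contraction of the Gaussian measure \cite{C}, and conjectured a spherical analogue for closed manifolds of positive Ricci curvature. Beck and Jerison \cite{BJ} raised the corresponding question for convex subsets of a hemisphere.

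Our aim is to construct such maps when the model has a strictly convex boundary, and to deduce \eqref{savo} for all eigenvalues. The results are stated in Section \ref{main}, and Section \ref{pre} collects preliminary facts. Section \ref{flow} studies a curvature flow in a ball of the sphere. Section \ref{real} shows that this flow applies to abstract surfaces, and Section \ref{end} completes the proofs.

\section{Main results}\label{main}

\subsection{Comparison theorem}
On a surface, the curvature data are lower bounds for the Gauss curvature and for the geodesic curvature of the boundary.

\begin{theorem}\label{comp}
Let $\Omega$ be a surface with curvature data $(K,H)$, where $K\geq0$, $H\geq0$ and $(K,H)\neq(0,0)$, and let $D=D(K,H)$. Then
\[
\lambda_k(\Omega,\sigma)\geq\lambda_k(D,\sigma)\qquad\text{for all }k\geq1\text{ and all }\sigma\in[0,\infty].
\]
If $0<\sigma<\infty$ and equality holds for some $k$, then $\Omega$ is isometric to $D$.
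\end{theorem}

\subsection{Domain monotonicity}
A plane domain whose boundary has curvature at least $1/R$ fits inside a disc of radius $R$. For such domains, the monotonicity theorem of \cite{GS} extends to the whole spectrum.

\begin{cor}\label{plane}
If $\Omega\subset\R^2$ and $\bd\Omega$ has curvature at least $1/R$, then every Robin eigenvalue of $\Omega$ with $\sigma\geq0$ is at least the corresponding eigenvalue of the disc of radius $R$.
\end{cor}

To our knowledge this is new even for the first positive Neumann eigenvalue. There it gives the optimal bound $(j'_{1,1})^2/R^2\approx3.39/R^2$, whereas the Payne--Weinberger inequality \cite{PW} with diameter $2R$ gives $\pi^2/4R^2\approx2.47/R^2$. On the sphere we have a statement in every dimension.

\begin{theorem}\label{sphere}
Let $\Omega$ be a convex domain with smooth boundary contained in a closed hemisphere $\sph n_+$. Then $\lambda_k(\Omega,\sigma)\geq\lambda_k(\sph n_+,\sigma)$ for all $k\geq1$ and $\sigma\in[0,\infty]$. If $0<\sigma<\infty$ and equality holds for some $k$, then $\Omega=\sph n_+$.
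\end{theorem}

\subsection{Contraction theorem}
Call $T:D\to\Omega$ a \emph{transport contraction} if it is $1$-Lipschitz, $T(\bd D)=\bd\Omega$, and $T$ pushes the normalized volume of $D$ forward to the normalized volume of $\Omega$. Both theorems above are consequences of the following one.

\begin{theorem}\label{contr}
In the setting of Theorem \ref{comp} there is a transport contraction $D\to\Omega$. In the setting of Theorem \ref{sphere} there is a transport contraction $\sph n_+\to\Omega$.
\end{theorem}

\subsection{Sharpness, method of proof}
The inequalities are attained by the model, for all $k$ and $\sigma$ simultaneously. Two examples show the role of the hypotheses.

\smallskip
a) \emph{Curvature data do not control the whole spectrum when $n\geq3$.} A long, thin, round cylinder in $\R^n$ with smoothly rounded ends has curvature data $(0,1)$. For each fixed $k$, its $k$-th eigenvalue is asymptotically at most the first eigenvalue of the cross-section, as the length tends to infinity. For large $k$ this is less than $\lambda_k(D,\sigma)$.

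\smallskip
b) \emph{Inclusion in a disc is not enough when $k\geq2$.} A thin rectangle inscribed in the unit disc has $\lambda_2(\cdot,0)$ close to $\pi^2/4<3.39$. The same inequality between the two second eigenvalues persists after rounding the corners, and for small $\sigma>0$.

\smallskip
We do not treat $K<0$ or $H<0$, nor the equality case for $\sigma\in\{0,\infty\}$. We also leave open whether Corollary \ref{plane} holds in $\R^n$ when all principal curvatures are at least $1/R$.

The proof has two steps. We first realize $\Omega$ as a convex surface in a ball of $\sph3$, with boundary on the boundary of that ball. For this we glue a long cone to $\Omega$, apply Alexandrov's embedding theorem, and show that the cone cannot bend. We then run the inverse mean curvature flow with free boundary. It stretches all lengths, multiplies the area element by a constant, and ends at a totally geodesic disc.

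The free boundary flow in the Euclidean ball is due to Lambert and Scheuer \cite{LS}, and Section \ref{flow} adapts their scheme to the sphere. A smooth free boundary embedding theorem in the Euclidean ball was proved by Koerber \cite{Ko}. Contractions were first obtained from a flow by Kim and Milman \cite{KM}. As far as we recall, the inverse mean curvature flow of \emph{closed} hypersurfaces has been used for this purpose in recent preprints on Milman's conjecture, for which we cannot give a reference. We therefore claim no priority for that idea, nor for the contractions with $H=0$, which are related to the closed case by doubling. The main contribution is the case $H>0$ and its consequences for the Robin spectrum.

\section{Preliminary facts}\label{pre}

\subsection{Contractions and eigenvalues}

\begin{lemma}\label{spec}
Let $D$ be a ball in a space form and let $T:D\to\Omega$ be a transport contraction. Then $\lambda_k(\Omega,\sigma)\geq\lambda_k(D,\sigma)$ for all $k$ and $\sigma\in[0,\infty]$. If equality holds for some $k$ and some $\sigma\in(0,\infty)$, then $|\bd\Omega|/|\Omega|=|\bd D|/|D|$.
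\end{lemma}

\begin{proof}
Put $J=|\Omega|/|D|$. The map $T$ sends the $\varepsilon$-neighborhood $D_\varepsilon$ of $\bd D$ into the $\varepsilon$-neighborhood $\Omega_\varepsilon$ of $\bd\Omega$. Hence $J\int_{D_\varepsilon}\phi\circ T\leq\int_{\Omega_\varepsilon}\phi$ for every continuous $\phi\geq0$. Dividing by $\varepsilon$ and letting $\varepsilon\to0$, we see that the measure
\[
m=dv_{\bd\Omega}-J\,T_*dv_{\bd D}
\]
is non-negative. Let $u$ be smooth on $\Omega$ and $v=u\circ T$. Then
\[
J\int_Dv^2=\int_\Omega u^2,\qquad J\int_D|\nabla v|^2\leq\int_\Omega|\nabla u|^2,\qquad J\int_{\bd D}v^2\leq\int_{\bd\Omega}u^2 .
\]
Moreover $v$ vanishes on $\bd D$ if $u$ vanishes on $\bd\Omega$. Choose $u\neq0$ in the span of the first $k$ eigenfunctions of $\Omega$ so that $v$ is orthogonal to the first $k-1$ eigenfunctions of $D$. We get
\[
\lambda_k(D,\sigma)\leq\mathcal R_D(v)\leq\mathcal R_\Omega(u)\leq\lambda_k(\Omega,\sigma).
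\]

Suppose that equality holds and $0<\sigma<\infty$. Then $v$ is an eigenfunction of $D$ and $\int u^2\,dm=0$. The restriction of $v$ to $\bd D$ is real analytic. It is not identically zero, since otherwise $v$ would have zero Cauchy data. So its zero set is null, and so is the image of that set under $T$, which is the zero set of $u$ on $\bd\Omega$. Since $m\leq dv_{\bd\Omega}$, it follows that $m=0$, that is, $|\bd\Omega|=J|\bd D|$.
\end{proof}

\subsection{Passing to the limit}\label{limit}
We shall also consider transport contractions onto Lipschitz hypersurfaces with boundary in $\sph{n+1}$, equipped with the length metric and the Hausdorff measure. Suppose that $S_j\to S$ and $\bd S_j\to\bd S$ in the Hausdorff sense, and that the volume measures converge weakly. Suppose also that the radii and curvatures of the balls $D_j$ converge to those of $D$. Then transport contractions $D_j\to S_j$ subconverge to a transport contraction $D\to S$.

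Indeed, identify $D_j$ with $D$ by radial scaling and apply the Arzel\`a--Ascoli theorem. The conditions on the boundary and on the measure pass to the limit. The limit map does not increase ambient distances, hence does not increase the length of any curve, and $D$ is a length space. The same argument applies to a uniformly convergent sequence of metrics on a fixed $\Omega$.

\subsection{Convex caps}
Fix a point $o\in\sph{n+1}\subset\R^{n+2}$, and let $B$ be the open geodesic ball with center $o$ and radius $R<\pi/2$. We identify the open hemisphere about $o$ with $\R^{n+1}=o^\perp$ by central projection. This preserves convexity and the positivity of the second fundamental form, and it turns $B$ into the Euclidean ball of radius $\varrho=\tan R$. In both metrics, a hypersurface is orthogonal to $\bd B$ at a point exactly when its tangent plane there contains the origin. A closed convex cone is called \emph{proper} if it has interior points and contains no line.

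\begin{defi}
Let $C\subset\R^{n+1}$ be a proper cone, and let $E$ be a closed convex set with
\[
C\setminus B\subset E\subset C,\qquad 0\notin E .
\]
The hypersurface $S=\bd E\cap\overline B$, with boundary $\bd S=\bd C\cap\bd B$, is called a \emph{cap}. It is a \emph{smooth cap} if it is smooth up to the boundary, orthogonal to $\bd B$, and has positive definite second fundamental form.
\end{defi}

Note that $E+C=E$. Choose orthonormal coordinates $(y,z)\in\R^n\times\R$ with $(0,1)$ in the interior of $C$. Then $C=\{z\geq\gamma(y)\}$ and $E=\{z\geq f(y)\}$, where $\gamma\leq f$ are convex Lipschitz functions and $\gamma$ is homogeneous of degree one. If $\gamma\geq0$, then $S$ is the graph of $f$ over $\{|(y,\gamma(y))|\leq\varrho\}$, and $f=\gamma$ outside this set. As $C$ is proper, we can choose the coordinates so that $\gamma(y)>0$ for $y\neq0$.

\begin{lemma}\label{global}
Let $X$ be an immersion of the closed $n$-disc in $\R^{n+1}$ with positive definite second fundamental form. Suppose that $X$ maps the boundary into $\bd B$, and that the outer conormal is the outer normal of $B$. Then $X$ is an embedding onto a smooth cap.
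\end{lemma}

\begin{proof}
Let $\Gamma$ be the image of the boundary, and attach the rays $\{sx:s\geq1\}$, $x\in\Gamma$. The result is a complete $C^{1,1}$ hypersurface with non-negative second fundamental form, which is strictly convex at some point. By van Heijenoort's theorem \cite{vH}, a complete, connected, locally convex hypersurface of dimension $n\geq2$ with a point of strict convexity is embedded and bounds a convex set $E$.

The recession cone $C=\lim_{\varepsilon\to0}\varepsilon E$ is bounded by the cone over $\Gamma$. It is proper, because $E$ contains no line and $\Gamma$ lies in no hyperplane through the origin. The tangent planes of $\bd C$ support $E$, so $E\subset C$. Every point of $C\setminus B$ has the form $sp$, with $s\geq1$ and $p$ in the convex hull of $\Gamma$. It therefore lies in $E+C=E$. Finally $0\notin E$, since otherwise $E=C$.
\end{proof}

\begin{lemma}\label{smooth}
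Every cap is a limit of smooth caps, in the sense of Section \ref{limit}.
\end{lemma}

\begin{proof}
Take coordinates with $\gamma>0$ off the origin, and fix $0<\eta<f(0)/2$. Approximate $\gamma$ by a positive homogeneous function $\gamma_1$ which is smooth off the origin, and whose Hessian at $y$ is non-negative with kernel $\R y$. Put $\rho(y)=|(y,\gamma_1(y))|$ and
\[
\gamma_2=\gamma_1+\varepsilon(\varrho-\rho)^2\qquad\text{on }\{0<\rho\leq\varrho\}.
\]
Both $\nabla^2\rho$ and $\nabla^2\gamma_1$ are homogeneous of degree $-1$ and annihilate $y$, so $\nabla^2\rho\leq c\,\nabla^2\gamma_1$ for some constant $c$. For small $\varepsilon$ we obtain
\[
\nabla^2\gamma_2\geq\tfrac12\nabla^2\gamma_1+2\varepsilon\,d\rho\otimes d\rho>0 .
\]

Next, approximate $f-\eta$ by a smooth function $f_1$ with positive definite Hessian. If all the approximations are close enough, then $f_1>\gamma_2$ near $0$ and $f_1<\gamma_2$ near $\{\rho=\varrho\}$. A regularized maximum of $f_1$ and $\gamma_2$ is then smooth and has positive definite Hessian. Along $\{\rho=\varrho\}$ its graph is tangent to the cone $\{z=\gamma_1\}$, so the graph is a smooth cap by Lemma \ref{global}.

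Extend these functions by $\gamma_1$, and let $\eta$ and the errors tend to zero. We obtain convex functions converging locally uniformly to $f$. Their gradients are locally bounded and converge almost everywhere, which gives the convergence of the volume measures.
\end{proof}

\section{Contractions onto caps}\label{flow}

Let $D_R$ be a geodesic ball of radius $R$ in $\sph n$, and put $H=\cot R>0$.

\begin{theorem}\label{cap}
For every cap $S$ in $B$ there is a transport contraction $D_R\to S$.
\end{theorem}

By Lemma \ref{smooth} and Section \ref{limit}, we may assume that $S$ is a smooth cap.

\subsection{The flow}
All quantities below refer to the spherical metric. Let $\nu$ be the unit normal pointing out of $E$, let $h$ be the second fundamental form or the associated endomorphism, and let $\mu$ be the outer conormal. Put $F={\rm tr}\,h$ and $w=1/F$. We consider hypersurfaces $S_t$, parametrized by $X_t$, with
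\begin{equation}\label{imcf}
\bd_tX=w\nu,\qquad \bd S_t\subset\bd B,\qquad S_t\perp\bd B,\qquad S_0=S .
\end{equation}
For graphs along a vector field tangent to $\bd B$, this is a scalar parabolic equation with an oblique boundary condition. We use two standard facts about it, which do not depend on the ambient curvature; see \cite{St,LS}, and \cite{Li} for the linear theory.

\smallskip
(P1) There is a solution for a short time. It is smooth for $t>0$ and tends to $S$ in $C^2$ as $t\to0$. By Section \ref{limit} it is enough to treat $S_{t}$ for small $t>0$, so we may assume that the solution is smooth up to $t=0$. Let $[0,t_*)$ be the maximal interval on which it is smooth with $F>0$.

\smallskip
(P2) If $t_*<\infty$, then $|h|$ and $w$ cannot both be bounded. Indeed, in that case the equation is uniformly parabolic, with $C^2$ bounds in local graph coordinates. The Krylov--Safonov estimate for \eqref{w} below gives a H\"older bound for $w$, and the Schauder estimates allow us to continue the solution.

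\smallskip
Let $\LL=\bd_t+w^2\Delta$, where $\Delta$ is the non-negative rough Laplacian of $S_t$. We combine the first variation formulas, in particular $\bd_th=-\nabla^2w-w(h^2+I)$, with Simons' identity
\[
-\Delta h=\nabla^2F+Fh^2-|h|^2h+nh-FI
\]
and with $\Delta X=F\nu+nX$. For a fixed $a\in\R^{n+2}$ this gives
\begin{align}
&\bd_tg=2wh,\qquad \bd_t\,dv=dv,\label{metric}\\
&\LL w=w^3(|h|^2+n),\label{w}\\
&\LL h=w^2(|h|^2-n)h-2wh^2-2w^3\,\nabla F\otimes\nabla F,\label{h}\\
&\LL\scal Xa=2w\scal\nu a+nw^2\scal Xa.\label{lin}
\end{align}

On the boundary, we differentiate the orthogonality condition in time and in a direction $Y$ tangent to $\bd S_t$. As $\bd B$ is umbilic with curvature $H$, we find
\begin{equation}\label{bw}
\bd_\mu w=Hw,\qquad h(\mu,Y)=0 .
\end{equation}
Thus $\mu$ is a principal direction, with curvature $\kappa_n$ say. Let $e_1,\dots,e_{n-1}$ be the other principal directions. Differentiating the second identity along the boundary and using the Codazzi equation gives the first formula below. The second then follows from $\bd_\mu F=-HF$:
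\begin{equation}\label{bh}
\nabla_\mu h_{ii}=H(\kappa_n-\kappa_i)\quad(i<n),\qquad \nabla_\mu h_{nn}=-nH\kappa_n .
\end{equation}

\subsection{Convexity is preserved}

\begin{lemma}\label{convex}
For all $t<t_*$ the hypersurface $S_t$ is a smooth cap, and $0<h\leq(\max_{S_0}F)\,g$. Moreover $t_*<\infty$.
\end{lemma}

\begin{proof}
By \eqref{bw}, $w$ cannot have a minimum on the boundary. By \eqref{w}, its minimum therefore does not decrease, so $F\leq\max_{S_0}F$.

As long as $h>0$, put $\beta={\rm tr}\,h^{-1}$. In a principal frame, \eqref{h} gives
\[
\LL\beta=-w^2(|h|^2-n)\beta+2nw+2w^3\sum_i\frac{(\nabla_iF)^2}{\kappa_i^2}-2w^2\sum_{i,j,l}\frac{(\nabla_lh_{ij})^2}{\kappa_i^2\kappa_j}.
\]
Keep only the terms $l=j$ in the last sum. By the Codazzi equation and the Cauchy--Schwarz inequality,
\[
\sum_j\frac{(\nabla_jh_{ij})^2}{\kappa_j}=\sum_j\frac{(\nabla_ih_{jj})^2}{\kappa_j}\geq w(\nabla_iF)^2 .
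\]
Since $\beta\geq n^2w$, we obtain $\LL\beta\leq(nw^2+1)\beta$. On the boundary, \eqref{bh} gives $\bd_\mu\beta\leq nH\beta$.

Choose $A$ with $A\sin R>nH$, and let $Q=\log\beta+A\scal Xo$. Then $\bd_\mu Q<0$, so the maximum of $Q$ is interior. At such a point $|\nabla\log\beta|\leq A$, and \eqref{lin} bounds $\bd_tQ$ from above in terms of $n$, $A$ and $\max w$. As $w$ is bounded on compact subintervals of $[0,t_*)$, so is $\beta$. Hence $h$ remains positive definite.

By Lemma \ref{global}, $S_t$ is a smooth cap as long as it lies in the open hemisphere. Caps lie in $\overline B$, so by continuity this holds for all $t<t_*$. Finally, $S_t$ is part of the boundary of a convex subset of $\overline B$, so its volume is bounded. That volume equals $e^t|S_0|$, whence $t_*<\infty$.
\end{proof}

\subsection{The limit is totally geodesic}
Let $E_t\subset C_t$ be the convex set and the cone associated with $S_t$. Both increase with $t$, because their boundaries move outward. Let $E_*\subset C_*$ be the closures of their unions. Then $C_*\setminus B\subset E_*$ and $E_*+C_*=E_*$.

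\begin{lemma}\label{half}
$E_*=C_*$ is a half-space.
\end{lemma}

\begin{proof}
Write $\bd E_t$ as the graph of $f_t$, in coordinates for which $(0,1)$ is interior to $C_0$. The $f_t$ are uniformly Lipschitz and locally bounded. By Lemma \ref{convex}, the Euclidean curvatures of $\bd E_t$ are uniformly bounded, on the cap and hence on the conical part. So the $f_t$ have uniformly bounded second derivatives, and $\bd E_*$ is of class $C^1$.

If $C_*$ contains a line, then $\bd C_*$ is invariant under translations along it and is $C^1$ outside $\overline B$. It is therefore $C^1$ at the origin, so $C_*$ is a half-space. By convexity $E_*=C_*$, as claimed.

Suppose instead that $C_*$ is proper. Then $0\notin E_*$, since otherwise $E_*=C_*$ would not be $C^1$ at the origin. Hence there are a unit vector $e\perp o$ and $\delta\in(0,1)$ with $\scal Xe\geq2\delta$ on every $S_t$. Put
\[
a=e+\delta(\cos R)\,o,\qquad \Psi=\scal Xa-\delta .
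\]
Then $|a|^2\leq2$ and $\delta\leq\Psi\leq1$. If $r$ is the distance to $o$, then $\Psi$ is the sum of $\scal Xe$ and $\delta(\cos R\cos r-1)$. Each summand satisfies $\bd_\mu\psi=H\psi$ on the boundary. By \eqref{bw}, the quotient $\zeta=w/\Psi$ satisfies $\bd_\mu\zeta=0$. From \eqref{w}, \eqref{lin} and $w|h|\leq1$ we get
\begin{align*}
\LL\zeta-2w^2\scal{\nabla\log\Psi}{\nabla\zeta}
&=\zeta\Big(w^2|h|^2-\frac{2w\scal\nu a+n\delta w^2}{\Psi}\Big)\\
&\leq\zeta\Big(1+\frac{2}{n\delta^2}\Big).
\end{align*}
By the maximum principle, $\zeta$ grows at most exponentially. So $w$ is bounded on $[0,t_*)$, which together with Lemma \ref{convex} contradicts (P2).
\end{proof}

\subsection{Proof of Theorem \ref{cap}}
Choose coordinates with $E_*=C_*=\{z\geq0\}$, and identify $D_R$ with $\overline B\cap\{z=0\}$. For $t$ near $t_*$, the functions $f_t\geq\gamma_t\geq0$ which describe $E_t$ and $C_t$ tend to $0$ locally uniformly. They are convex, so their Lipschitz constants on bounded sets also tend to $0$. Consider
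\[
\Phi_t:D_R\to S_t,\qquad \Phi_t(y)=(y',f_t(y')),\qquad y'=\frac{|y|}{|(y,\gamma_t(y))|}\,y .
\]
This is a homeomorphism, and the Lipschitz constants of $\Phi_t$ and $\Phi_t^{-1}$ tend to $1$.

Since $h>0$, equation \eqref{metric} shows that $X_0\circ X_t^{-1}:S_t\to S_0$ is $1$-Lipschitz and has constant Jacobian $e^{-t}$. It also maps boundary onto boundary. As $t\to t_*$, a subsequence of the maps $X_0\circ X_t^{-1}\circ\Phi_t$ therefore converges to a transport contraction $D_R\to S_0$. \qed

\section{Surfaces as caps}\label{real}

\begin{theorem}\label{embed}
Let $0<R<\pi/2$. Let $\Omega$ be a surface with Gauss curvature greater than $1$, whose boundary has geodesic curvature greater than $\cot R$. Then $\Omega$ is isometric to a cap in a ball $B\subset\sph3$ of radius $R$.
\end{theorem}

We use three known results. The last two are classical; see \cite{A} and \cite[Chapter V]{P}.

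\smallskip
(HW) If a compact surface has Gauss curvature at least $1$ and boundary curvature at least $\cot R\geq0$, then its boundary has length at most $2\pi\sin R$ (Hang and Wang \cite{HW}).

\smallskip
(A1) Glue two discs of curvature at least $1$, in Alexandrov's sense, along boundaries of equal length, so that the sum of the two geodesic curvatures is non-negative. The resulting sphere has curvature at least $1$. Every such sphere is isometric to the boundary of a closed convex set in $\sph3$, or to a doubly covered convex domain of $\sph2$.

\smallskip
(A2) On a convex surface in $\sph3$, the intrinsic curvature measure is the area plus the extrinsic curvature. The extrinsic curvature of a set is the area of the set of poles of the great spheres which support the surface there.

\subsection{Gluing a cone}
By the Gauss--Bonnet theorem $\Omega$ is a disc. By (HW), the number $\theta=|\bd\Omega|/\sin R$ is at most $2\pi$. Let $U$ be the spherical cone with vertex $P$ and metric
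\[
ds^2+\sin^2s\,d\phi^2,\qquad 0\leq s<\pi-R,\qquad \phi\in\R/\theta{\bf Z}.
\]
Its boundary has length $|\bd\Omega|$ and geodesic curvature $-\cot R$. So (A1) applies to $\Sigma=\Omega\cup U$.

A doubly covered domain is locally isometric to $\sph2$ outside a nowhere dense set. So is the boundary of a convex set containing two antipodal points. Since $\Omega$ has curvature greater than $1$, both cases are excluded. We may thus identify $\Sigma$ with the boundary of a convex body $\mathcal E$ contained in an open hemisphere of $\sph3$.

\subsection{The cone does not bend}

\begin{lemma}\label{rigid}
For each $x\in U$, the great circle arc $[P,x]$ lies in $\bd\mathcal E$.
\end{lemma}

\begin{proof}
First, $U\setminus\{P\}$ contains no extreme point of $\mathcal E$. Otherwise a great sphere would cut off a small piece of $\bd\mathcal E$ contained in $U\setminus\{P\}$. That piece would be supported by an open set of great spheres, so it would have positive extrinsic curvature. This contradicts (A2), because $U\setminus\{P\}$ is locally isometric to $\sph2$.

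Hence each $x\in U\setminus\{P\}$ lies in the relative interior of a face $\mathcal F$ of $\mathcal E$ of dimension $1$ or $2$. It suffices to show that $P\in\mathcal F$.

Suppose that $\mathcal F$ is an arc. It is a geodesic of $\Sigma$ of length less than $\pi$. Its endpoints are extreme points, so they do not lie in $U\setminus\{P\}$. Along a unit speed geodesic of $U$ which misses $P$, we have
\[
\cos s=c\cos(\tau-\tau_0),\qquad 0\leq c<1,
\]
where $\tau$ is the arclength. Now $U=\{\cos s>-\cos R\}$ and $\cos R>0$. So such a geodesic stays in $U$ on an interval of length greater than $\pi$. This is impossible for $\mathcal F$, and therefore $P\in\mathcal F$.

Suppose that $\mathcal F$ has dimension $2$, and follow the radial geodesic from $x$ towards $P$. Either it reaches $P$ within $\mathcal F$, or it meets the relative boundary of $\mathcal F$ at a point of $U\setminus\{P\}$. That point is interior to a one-dimensional face contained in $\mathcal F$, which contains $P$ by the previous case.
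\end{proof}

\subsection{Proof of Theorem \ref{embed}}
The arcs of Lemma \ref{rigid} are shortest paths in $\Sigma$. So the radial geodesics of $U$ are great circle arcs of length $\pi-R$, and near $P$ the body $\mathcal E$ coincides with its tangent cone. Put $o=-P$, and let $B$ be the ball of radius $R$ about $o$. Let $\widehat C\supset\mathcal E$ be the union of the half great circles from $P$ to $o$ whose initial direction lies in that tangent cone. Then $\overline U=\bd\widehat C\setminus B$.

In the central projection at $o$, the set $\widehat C$ becomes a convex cone $C$ and $\mathcal E$ becomes a closed convex set $E\subset C$. The cone $C$ is proper, since a line in $\bd C$ would give two antipodal points of $U$. Also $0\notin E$, because $P\in\mathcal E$. As $E$ is convex and contains $\bd C\setminus B$, it contains $C\setminus B$. Taking arcs to $P$, we see that $\mathcal E$ and $\widehat C$ coincide outside $B$. Hence $\Omega=\Sigma\setminus U$ is the cap $\bd E\cap\overline B$. \qed

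\section{Proof of the main theorems}\label{end}

\subsection{Proof of Theorem \ref{contr} for surfaces}
Suppose first that $K,H>0$ and that both curvature inequalities are strict. After rescaling, $K=1$ and $H=\cot R$ with $0<R<\pi/2$. Theorems \ref{embed} and \ref{cap} then give a transport contraction from $D_R=D(1,H)$ onto $\Omega$.

In general, let $G$ and $\kappa$ be the Gauss and geodesic curvatures of $(\Omega,g)$. Those of $g_\varepsilon=e^{2\varepsilon\phi}g$ are
\[
e^{-2\varepsilon\phi}(G+\varepsilon\Delta\phi)\qquad\text{and}\qquad e^{-\varepsilon\phi}\Big(\kappa-\varepsilon\frac{\bd\phi}{\bd N}\Big).
\]
If $K=0$, choose a smooth $\phi$ with $\Delta\phi=1$. If $H=0$, choose it with $\bd\phi/\bd N=-1$. Otherwise take $\phi=0$. In each case there are positive numbers $K_\varepsilon\to K$ and $H_\varepsilon\to H$ which are strict lower bounds for the curvatures of $g_\varepsilon$, for small $\varepsilon>0$. The discs $D(K_\varepsilon,H_\varepsilon)$ converge to $D(K,H)$, and Section \ref{limit} gives the required map. \qed

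\subsection{Proof of Theorem \ref{contr} for convex domains of the sphere}
We may assume that $\Omega$ is not a hemisphere. As its boundary is smooth, it then contains no antipodal points. View $\sph n$ as the unit sphere of $o^\perp$, so that the cone $C$ over $\Omega$ is proper. Let $S$ be the cap defined, for $\varrho=1$, by the closed convex hull of $C\setminus B$.

For every $\varrho>0$, the dilate $\varrho S$ is a cap in the ball of radius $R=\arctan\varrho$. In $\sph{n+1}$ it is the image of $S$ under
\[
x\mapsto\frac{o+\varrho x}{|o+\varrho x|}.
\]
As $\varrho\to\infty$, these maps converge in $C^1$, near $S$, to $x\mapsto x/|x|$. The limit sends $S$ onto $\Omega$ and $\bd S$ onto $\bd\Omega$, and it is one-to-one over the interior of $\Omega$. By the area formula, the caps converge to $\Omega$ in the sense of Section \ref{limit}. Since $D_R\to\sph n_+$, Theorem \ref{cap} gives the assertion. \qed

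\subsection{Proof of Theorems \ref{comp} and \ref{sphere}}
The inequalities follow from Theorem \ref{contr} and Lemma \ref{spec}; Corollary \ref{plane} is the case $K=0$. In Theorem \ref{sphere} the curvature data are $(1,0)$ and $D=\sph n_+$.

Suppose that equality holds for some $k$, with $0<\sigma<\infty$. By Lemma \ref{spec}, $|\Omega|/|\bd\Omega|=|D|/|\bd D|$. Let $R$ be the radius of $D$, and let $\Theta>0$ be its volume density on $[0,R)$ in normal coordinates from the boundary. By Kasue's theorem \cite[Theorem A]{K1}, the inradius $R_\Omega$ of $\Omega$ is at most $R$, with equality only if $\Omega$ is isometric to $D$. The Heintze--Karcher inequality \cite{HK} gives
\[
\frac{|\Omega|}{|\bd\Omega|}\leq\int_0^{R_\Omega}\Theta\leq\int_0^R\Theta=\frac{|D|}{|\bd D|}.
\]
Hence $R_\Omega=R$, and $\Omega$ is isometric to $D$. \qed

\end{document}
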